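\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\supp}{\operatorname{supp}}

\title[Global stability for Newtonian repulsion]{Global stability of the aggregation equation with Newtonian repulsion and convex attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, in every dimension $N\ge2$ and for every $q>1$, all bounded compactly supported solutions of the aggregation equation with Newtonian repulsion and attraction $|x|^q/q$ converge exponentially fast to a translate of one radial steady state. For these exponents, this confirms a conjecture of Fetecau, Huang and Kolokolnikov.
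\vskip5pt\noindent
\textsc{Keywords}: Aggregation equation; {\L}ojasiewicz inequality; equilibrium measures.
\vskip5pt\noindent
\textsc{AMS subject classifications}: 35B40; 35Q92; 31B15; 35R35; 49Q22.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

This paper determines the long-time behaviour of a basic model of swarming, in which individuals repel each other through the Newtonian potential and attract each other through a power of their distance.

The population is a probability density $\rho_t$ on $\R^N$, $N\ge2$, which evolves by
\begin{equation}\label{flow}
\partial_t\rho_t=\operatorname{div}(\rho_t\n\xi_{\rho_t}),\qquad \xi_\rho:=(\Gamma+W)*\rho .
\end{equation}
Here $\Gamma$ is the fundamental solution of $-\Delta$ and $W(x)=|x|^q/q$. The barycenter is conserved, and
\begin{equation}\label{energy}
\frac{d}{dt}\F(\rho_t)=-\D(\rho_t),\qquad\text{where}\quad \F(\rho):=\frac12\int\xi_\rho\,d\rho,\quad \D(\rho):=\int|\n\xi_\rho|^2\,d\rho .
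\end{equation}
Indeed, \eqref{flow} is the gradient flow of $\F$ for the quadratic Wasserstein distance $d_2$. The repulsive part of $\F$ is convex along linear interpolations, and for $q\ge1$ the attractive part is convex along displacement interpolations. In general their sum has neither property.

The model was studied by Fetecau, Huang and Kolokolnikov \cite{FHK} for $q\ge2$, and by Fetecau and Huang \cite{FH} for $q>2-N$. They constructed a radial steady state supported on a ball and conjectured, on the basis of simulations, that it is a global attractor. For $q=2$ the equation can be solved along characteristics, and convergence was proved in \cite{BLL}. Uniform bounds on the support were obtained in \cite{BCY}. Shu and Tadmor \cite{ST} proved convergence at an algebraic rate when the attraction is replaced by a radial external field, and uniqueness of steady states for nearly quadratic attraction.

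On the variational side, minimizers are compactly supported \cite{CCP} and solve an obstacle problem \cite{CDM}. Lopes \cite{Lop} proved their uniqueness and symmetry for $2\le q\le4$, where $\F$ is linearly convex at fixed barycenter; see \cite{CS,Shu} for extensions of this method. For milder repulsion, symmetry can fail when $q$ is large \cite{BCH}. As far as we know, the conjecture was open for every $q\neq2$, and for large $q$ even the symmetry of minimizers was unknown.

\smallskip
We prove the conjecture for all $q>1$, with an exponential rate. Throughout, a \emph{density} is a nonzero, nonnegative, bounded function with compact support, and a \emph{steady state} is a probability density with $\D(\rho)=0$.

\begin{theorem}\label{main}
Let $N\ge2$, $q>1$ and $W(x)=|x|^q/q$. There is exactly one steady state $\rho_*$ with barycenter $0$. It is radial, and its support is a ball $\overline B_{R_*}$. Moreover, there is $c=c(N,q)>0$ such that every solution of \eqref{flow} starting from a probability density with barycenter $\tau$ satisfies, for some $C>0$ and all $t\ge0$,
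\begin{itemize}
\item[(i)] $\F(\rho_t)-\F(\rho_*)+d_2\big(\rho_t,\rho_*(\cdot-\tau)\big)\le Ce^{-ct}$;
\item[(ii)] $\|\rho_t-\rho_*(\cdot-\tau)\|_{L^1}\le Ce^{-ct}$ and $\supp\rho_t\subset B_{R_*+Ce^{-ct}}(\tau)$.
\end{itemize}
\end{theorem}

The uniqueness statement needs neither homogeneity nor radial symmetry of $W$.

\begin{theorem}\label{rigid}
Let $W\in C^1(\R^N)\cap W^{2,1}_{loc}(\R^N)$ be even, strictly convex and superlinear, with $D^2W>0$ almost everywhere. If $\rho$ is a steady state, then its translates are the only minimizers of $\F$ among compactly supported probability measures. In particular, any two steady states differ by a translation.
\end{theorem}

Our scheme is the one by which De Gennaro, Diana, Kubin and Kubin \cite{DDKK} proved the stability of two volume-preserving geometric flows; see also \cite{JMOS,DK}. There, a quantitative Alexandrov theorem is read as a {\L}ojasiewicz inequality with sharp exponent, so that the energy decays exponentially. A quantitative isoperimetric inequality then turns this into decay of the distance. The corresponding pair of estimates for \eqref{flow} is
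\begin{equation}\label{pair}
c\,d_2(\rho,\rho_*)^2\le\F(\rho)-\F(\rho_*)\le C\,\D(\rho).
\end{equation}
Neither follows by linearization, because the support of $\rho$ is arbitrary and $\D$ does not see its holes.

The main new ingredient is a Pr\'ekopa--Leindler inequality for the Coulomb energy (Theorem \ref{PL}). It is a functional counterpart of Borell's Brunn--Minkowski inequality for capacity \cite{Bor}, and of the one-dimensional result in \cite{Led}. To prove it, we replace the Legendre transform of the Coulomb potential, which is not convex, by a transform built from mountain pass levels. The result is a subsolution of a Hessian equation, and subsolutions can be averaged. The special role of harmonic functions whose Hessian has one negative eigenvalue is known from \cite{GW}, and the convexity behind the averaging is akin to that in \cite{ALL}.

The proof proceeds as follows. We first differentiate the Pr\'ekopa--Leindler inequality, in the spirit of \cite{BL}, to show that at a steady state the Coulomb energy lies above its tangent along a suitable coupling. This gives Theorem \ref{rigid} and the first inequality in \eqref{pair}; for transport inequalities with a fixed external field, compare \cite{CHM}. Next, we show by a free boundary argument that $\xi_\rho$ is almost minimal on the support of $\rho$, with an error controlled by $\D(\rho)$. As in \cite{OV}, the first inequality in \eqref{pair} then implies the second. Finally, every solution enters the region where \eqref{pair} holds, and Gronwall's lemma applies.

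Convexity of $W$ is essential to the argument. We prove nothing for $2-N<q\le1$, which is also part of the conjecture as stated in \cite{FH}.

\section{Preliminary results}

We write $\Gamma(r)$ for the value of $\Gamma$ on $\partial B_r$, and $I(\mu):=\frac12\iint\Gamma(x-y)\,d\mu\,d\mu$. The constants $c,C$ may vary from line to line. If $\rho$ is a density, then $\Gamma*\rho\in W^{2,s}_{loc}$ for all $s<\infty$.

Let $\V$ be the class of superlinear functions $V\in C^2(\R^N)$ with $D^2V>0$. For such $V$, the Legendre transform $V^*$ belongs to $\V$, and $\n V^*=(\n V)^{-1}$.

\begin{definition}
Let $V\in\V$. A density $\rho$ is \emph{$V$-stationary} if $\n(\Gamma*\rho+V)=0$ on $S:=\supp\rho$.
\end{definition}

In that case the Hessian of $\Gamma*\rho+V$ vanishes almost everywhere on $S$, so that
\begin{equation}\label{dens}
\rho=\Delta V\,\mathbf 1_S\quad\text{a.e.}
\end{equation}
If $W$ is as in Theorem \ref{rigid} and $\rho$ is a steady state, then $W*\rho\in\V$ and $\rho$ is $(W*\rho)$-stationary. We recall the basic facts on equilibrium measures.

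\begin{theorem}[{\cite[Chapter 2]{Ser}}]
Let $V\in\V$ and $M>0$. Among compactly supported nonnegative measures of mass $M$, the functional $I(\mu)+\int V\,d\mu$ has a unique minimizer $\rho_{V,M}$, and this is a density. There is a constant $\lambda(V,M)$ such that $\Gamma*\rho_{V,M}+V\ge\lambda(V,M)$, with equality on the support.
\end{theorem}

In particular $\rho_{V,M}$ is $V$-stationary. We denote the minimum value by $\E(V,M)$.

\begin{lemma}\label{int}
We have $\E(V,M)=\lim_{M_0\downarrow0}\int_{M_0}^M\lambda(V,M')\,dM'$.
\end{lemma}
\begin{proof}
Use $\Gamma(x-y)\ge-|x|-|y|$ and compare with multiples of a fixed density. This shows that $\E(V,M)\to0$ as $M\to0$, and that $I(\rho)$ and $\int V\rho$, for $\rho=\rho_{V,M}$, are locally bounded in $M>0$. Now $\E(V,sM)\le s^2I(\rho)+s\int V\rho$, with equality at $s=1$. Hence $\E(V,\cdot)$ is locally Lipschitz, and $M\partial_M\E=2I(\rho)+\int V\rho=M\lambda$ for almost every $M$.
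\end{proof}

For a symmetric matrix $Q$, let $\sigma(Q)$ be the elementary symmetric function of degree $N-1$ of its eigenvalues. Thus $\sigma(Q)=\det Q\operatorname{tr}Q^{-1}$ if $Q$ is invertible. Let $\K$ be the closure of the component of $\{\sigma>0\}$ that contains the identity. This is a convex cone containing the nonnegative matrices, and $\sigma(Q+\e\,\mathrm{Id})\ge N\e^{N-1}$ for $Q\in\K$ and $\e\ge0$. We will use that
\begin{equation}\label{lor}
H^{-1}\in\K\quad\text{if $H$ is invertible, traceless, and has exactly one negative eigenvalue.}
\end{equation}
To see this, let $s>0$. As long as $H^{-1}+s\,\mathrm{Id}$ has a negative eigenvalue, its determinant and the trace of its inverse are both negative. So $\sigma(H^{-1}+s\,\mathrm{Id})>0$ for all $s>0$.

\begin{definition}
An upper semicontinuous function $u$ is \emph{admissible} if $D^2\chi(p)\in\K$ whenever $\chi\in C^2$ touches $u$ from above at $p$.
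\end{definition}

These are the $(N-1)$-convex functions of \cite[Section 2]{TW}. The class is closed under maxima and convex combinations, and mollifications of admissible functions have Hessian in $\K$.

The basic example is
\[
\Phi_M(p):=\inf_{r>0}\big(M\Gamma(r)+r|p|\big).
\]
For $N\ge3$ it equals $c_NM^{\frac1{N-1}}|p|^{\frac{N-2}{N-1}}$, and for $N=2$ it equals $\frac M{2\pi}\log|p|$ plus a constant. It is admissible in $\R^N$: away from $0$ this follows from \eqref{lor}, and at $0$ it cannot be touched from above when $N\ge3$, while it is subharmonic when $N=2$. We say that $u$ has a \emph{pole of mass $M$ and constant $\lambda$} if
\[
u(p)=\Phi_M(p)-\lambda+O(|p|)\quad\text{as }p\to0 .
\]

\begin{lemma}\label{mass}
Let $V\in\V$, and let $\Sigma\subset B_R$ be a compact neighbourhood of $0$. Let $u$ be continuous and admissible in $B_R\setminus\{0\}$, with a pole of mass $M$, and let $u=V^*$ in $B_R\setminus\Sigma$. Then
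\[
\int_\Sigma\sigma(D^2V^*)\,dp\ge M .
\]
The inequality is strict if, for some $\e>0$, the function $u-\e|p|^2$ is admissible in a ball $B'\subset\Sigma\setminus\{0\}$.
\end{lemma}
\begin{proof}
Fix $M'<M$. For small $r$ there is $a\in\R$ such that $\Phi_{M'}+a>u$ near $0$ and $\Phi_{M'}+a<u$ on $\partial B_r$. Replace $u$ by $\max\{u,\Phi_{M'}+a\}$ in $B_r$, which makes it admissible in $B_R$. Let $u_\eta$ and $V^*_\eta$ denote mollifications, and choose $R'<R$ with $\Sigma\subset B_{R'}$. Since $\sigma(D^2\,\cdot)$ is a null Lagrangian, for small $\eta$ we have
\[
\int_{B_{R'}}\sigma(D^2u_\eta)=\int_{B_{R'}}\sigma(D^2V^*_\eta).
\]
The integrand on the left is nonnegative and converges to $\sigma(D^2V^*)$ outside $\Sigma$. For smooth radial $f$,
\[
\int_{B_s}\sigma(D^2f)=|\mathbb S^{N-1}|\,s\,f'(s)^{N-1},
\]
so the contribution of a small ball around $0$ tends to $M'$. If $B'$ is present, we may assume that it is disjoint from $B_r$, and in the limit it contributes at least $N(2\e)^{N-1}|B'|$. Let $\eta\to0$ and then $M'\to M$.
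\end{proof}

We also need Loeper's inequality \cite{Loe}: for probability densities $\rho,\rho'\le\Lambda$,
\begin{equation}\label{loeper}
2I(\rho-\rho')=\|\n\Gamma*(\rho-\rho')\|_{L^2}^2\le\Lambda\,d_2(\rho,\rho')^2 .
\end{equation}

The last tool concerns approximate solutions of an obstacle problem, and is proved in Appendix \ref{app}. Given $\e_0>0$, we call $u$ \emph{flat at scale $r$} if, for some unit vector $e$ and some $s\ge0$,
\[
|\n u(x)-(x\cdot e-s)_+\,e|\le\e_0r\quad\text{in }B_r .
\]
We set $\kappa:=1/100$.

\begin{lemma}\label{flat}
Let $\Lambda>0$. There are $\e_0,\theta_0>0$ such that for every $\e>0$ there is $\eta>0$ with the following property. Let $u\in C^1(B_1)$ be flat at scale $1$, with $u(0)=0$ and $\Delta u=g-f$, where
\[
0\le f\le\Lambda,\qquad|g-1|\le\eta,\qquad|\n u(0)|\le\eta,\qquad\int_{B_1}f|\n u|^2\le\eta .
\]
Then $u\ge-\e$ in $B_\kappa$, and $u$ is flat at some scale $\theta\in[\theta_0,\kappa]$.
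\end{lemma}

\subsection{A priori bounds for the flow}

In this subsection $W=|x|^q/q$ with $q>1$. Set
\[
U_\rho:=\Delta W*\rho=(q+N-2)|x|^{q-2}*\rho,\qquad\text{so that}\qquad\Delta\xi_\rho=U_\rho-\rho .
\]
Let $\rho,\rho'\le\Lambda$ be probability densities supported in $B_R$. Cutting off the kernels near the origin and optimizing the cut-off radius, we find $\alpha=\alpha(N,q)>0$ and $C=C(N,q,\Lambda,R)$ such that
\begin{equation}\label{cont}
|\xi_\rho-\xi_{\rho'}|+|\n\xi_\rho-\n\xi_{\rho'}|+|U_\rho-U_{\rho'}|\le C\,d_2(\rho,\rho')^\alpha\quad\text{in }B_R .
\end{equation}
Likewise, $U_\rho$ is H\"older continuous and lies between two positive constants in $B_R$, uniformly in $\rho$.

By a \emph{solution} of \eqref{flow} we mean a weakly continuous distributional solution which, on bounded time intervals, is bounded and has bounded support. The field $-\n\xi_{\rho_t}$ is then log-Lipschitz and of Sobolev class, with locally bounded divergence. So $\rho_t$ is transported by its flow $X_t$, the identity \eqref{energy} holds, and by \cite{DL} almost every trajectory satisfies
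\begin{equation}\label{logistic}
\frac d{dt}\rho_t(X_t)=\rho_t(X_t)\big(U_{\rho_t}(X_t)-\rho_t(X_t)\big).
\end{equation}
Solutions exist for regular data by \cite{FHK,FH}, and for all probability densities by approximation and the next lemma (compare \cite{BCY}). Their uniqueness will not be needed.

\begin{lemma}\label{bounds}
Let $\rho_t$ be a solution with barycenter $0$, and let $R(t):=\max_{\supp\rho_t}|x|$. Then $R(t)$ and $\|\rho_t\|_\infty$ are bounded on $[0,\infty)$ in terms of their initial values. Moreover, along some sequence $t_n\to\infty$, the densities $\rho_{t_n}$ converge in $d_2$ to a steady state.
\end{lemma}
\begin{proof}
If $|y|\le|x|=R(t)$, then $(x-y)\cdot x\ge\frac12|x-y|^2$. By Jensen's inequality, $x\cdot\n W*\rho_t(x)\ge\frac12R(t)^q$. Hence, for almost every $t$,
\[
R'\le C\|\rho_t\|_\infty^{1-1/N}-\tfrac12R^{q-1}.
\]
If $q<2$, then $U_{\rho_t}\le C\|\rho_t\|_\infty^{(2-q)/N}$, and \eqref{logistic} bounds $\|\rho_t\|_\infty$. If $q\ge2$, then \eqref{logistic} gives $\|\rho_t\|_\infty\le\|\rho_0\|_\infty+C\sup_{[0,t]}R^{q-2}$. Since $(q-2)(1-1/N)<q-1$, the bounds follow in both cases.

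By \eqref{energy}, $\D(\rho_{t_n})\to0$ along some sequence $t_n\to\infty$. By \eqref{cont}, every limit point of $\rho_{t_n}$ has zero dissipation.
\end{proof}

\subsection{A Pr\'ekopa--Leindler inequality for the Coulomb energy}

Fix $V\in\V$ and a $V$-stationary density $\rho$ of mass $M$. Set
\[
S:=\supp\rho,\quad\Sigma:=\n V(S),\quad\varphi:=-\Gamma*\rho,\quad\varphi_p(x):=\varphi(x)-p\cdot x,\quad x_p:=\n V^*(p).
\]
Thus $\n\varphi=\n V$ on $S$, and $\varphi$ is harmonic outside $S$. By \eqref{dens} and the change of variables $p=\n V(x)$,
\begin{equation}\label{total}
\int_\Sigma\sigma(D^2V^*)\,dp=\int_S\Delta V\,dx=M .
\end{equation}
We begin with three observations.
\begin{itemize}
\item[(a)] The only possible critical point of $\varphi_p$ in $S$ is $x_p$.
\item[(b)] The function $\varphi_p$ has no local minimum outside $S$, and $D^2\varphi\ne0$ almost everywhere outside $S$.
\item[(c)] Let $p\ne0$ and let $O$ be a component of a set $\{\varphi_p<t\}$. Either $O$ is unbounded and $\inf_O\varphi_p=-\infty$, or $O$ is bounded and $\varphi_p$ attains its minimum over $O$ exactly at $x_p\in S$.
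\end{itemize}
Statement (a) holds because $\n V$ is injective. If (b) failed, $\n\varphi$ would be constant on a component of $\R^N\setminus S$. By (a), the boundary of that component would be a single point, which is impossible. The bounded case of (c) follows from (a) and (b). For the unbounded case, choose $L$ with $|\n\varphi|<|p|/2$ outside $B_L$. Since $\varphi=o(|x|)$, the ray $\{x+sp:s\ge0\}$ misses $B_L$ for every sufficiently distant $x\in O$, and $\varphi_p$ decreases to $-\infty$ along it.

For $p\ne0$, a \emph{competitor} is a compact connected set $K$ with $x_p\in K$ and $\min_K\varphi_p<\varphi_p(x_p)$. Define
\[
m(p):=\inf_{K}\max_K\varphi_p,\qquad\Theta(p):=m(p)-\varphi_p(x_p)\ge0,\qquad w_\rho:=V^*-\Theta .
\]
So $m(p)$ is a mountain pass level, and
\begin{equation}\label{wm}
w_\rho(p)=-m(p)-(V-\varphi)(x_p).
\end{equation}
By (a) and (b), a local minimum of $\varphi_p$ is necessarily strict. It follows that $\Theta(p)>0$ exactly when $x_p$ is a local minimum of $\varphi_p$. In particular $\{\Theta>0\}\subset\Sigma$.

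\begin{proposition}\label{adm}
The function $w_\rho$ is continuous and admissible in $\R^N\setminus\{0\}$. It satisfies $w_\rho\le V^*$, with equality outside $\Sigma$ and strict inequality near $0$. It has a pole of mass $M$ and constant $(V-\varphi)(x_0)$, where $x_0=\n V^*(0)\in S$.
\end{proposition}

\begin{proof}
We write $w=w_\rho$. When $\bar p\ne0$ is fixed, we put $\bar x=x_{\bar p}$. A competitor for $\bar p$ becomes a competitor for nearby $p$ once the segment $[\bar x,x_p]$ is added, and we do this without further mention.

\smallskip\noindent
\textbf{Step 1: continuity and the pole.} The last remark shows that $m$ is upper semicontinuous. Lower semicontinuity is clear where $\Theta=0$. If $\varphi_{\bar p}(\bar x)<t<m(\bar p)$, then by (c) the component $O$ of $\{\varphi_{\bar p}<t\}$ containing $\bar x$ is bounded. For $p$ near $\bar p$, the minimum of $\varphi_p$ on $\overline O$ is attained in $O$, hence at $x_p$. So every competitor meets $\partial O$, and $m(p)\ge t-o(1)$.

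Thus $\{\Theta>0\}$ is an open subset of $\Sigma$. As $\n(V-\varphi)=0$ on $S$, formula \eqref{wm} shows that $w+m$ is locally constant on this set.

Let $S\subset B_{R_0}$, let $p$ be small, and let $r$ attain the infimum defining $\Phi_M(p)$. On $\partial B_{r+R_0}$ we have
\[
\varphi_p\ge-\Phi_M(p)-R_0|p|>\varphi_p(0).
\]
Hence $x_p$ minimizes $\varphi_p$ on this ball, $\Theta(p)>0$, and $m(p)\ge-\Phi_M(p)-R_0|p|$. Conversely, take as competitor the segment $[x_p,0]$ followed by a long piece of the ray in direction $p$. Since $\varphi(x)\le-M\Gamma(|x|+R_0)$, this gives $m(p)\le-\Phi_M(p)+3R_0|p|$. The statement on the pole follows from \eqref{wm}, because $V-\varphi$ is constant near $x_0$.

\smallskip\noindent
\textbf{Step 2: if $\Theta(\bar p)=0$, then $\Theta(p)=o(|p-\bar p|)$.} We may assume $\bar p\in\Sigma$, so that $\n\varphi(\bar x)=\bar p$. Put $t=\varphi_{\bar p}(\bar x)$ and fix $r>0$. There are points $y_n\to\bar x$ with $\varphi_{\bar p}(y_n)<t$. By (c), each can be joined to $\partial B_r(\bar x)$ by a path in $\{\varphi_{\bar p}<t\}\cap\overline B_r(\bar x)$. A Hausdorff limit of these paths is a compact connected set $K\subset\{\varphi_{\bar p}\le t\}$ which joins $\bar x$ to some $y\in\partial B_r(\bar x)$.

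Suppose $\varphi_{\bar p}(y)=t$. By (a), either $y$ is not critical, or $\varphi$ is analytic near $y$. In both cases a short arc leads from $y$ into $\{\varphi_{\bar p}<t\}$. In the second case this follows from (b) and the curve selection lemma for semianalytic sets (see \cite{BM}). After adding this arc if necessary, $K$ is a competitor contained in $B_{2r}(\bar x)\cap\{\varphi_{\bar p}\le t\}$.

On $K$ we have $\varphi_p\le\varphi_p(\bar x)+2r|p-\bar p|$, while the oscillation of $\varphi_p$ on $[\bar x,x_p]$ is $o(|p-\bar p|)$. Therefore $\Theta(p)\le2r|p-\bar p|+o(|p-\bar p|)$, and $r$ is arbitrary.

\smallskip\noindent
\textbf{Step 3: points with $\Theta(\bar p)>0$.} Let $\chi\in C^2$ touch $w$ from above at $\bar p$. We claim that $z:=\n\chi(\bar p)$ satisfies
\begin{equation}\label{claim}
z\notin S,\qquad\n\varphi(z)=\bar p,\qquad\text{and either }D^2\varphi(z)=0\text{ or }D^2\chi(\bar p)\in\K .
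\end{equation}

Put $t=m(\bar p)$, and let $O$ be the component of $\{\varphi_{\bar p}<t\}$ containing $\bar x$. By (c), $O$ is bounded and $\varphi_{\bar p}$ is unbounded below on every other component. Some point $z'\in\partial O$ lies in the closure of $\{\varphi_{\bar p}<t\}\setminus O$. Otherwise $\varphi_{\bar p}\ge t$ on $A\setminus O$ for an open set $A\supset\overline O$. As there is no local minimum other than $\bar x$, we would have $\varphi_{\bar p}>t$ on $A\setminus\overline O$, and hence $m(\bar p)>t$.

Near a regular point the strict sublevel set is connected, so $z'$ is critical. By (a), $z'\notin S$. The components of a semianalytic set are locally finite and semianalytic. So the curve selection lemma gives two arcs from $z'$, one into $O$ and one into another component. We extend them to a competitor on which $\varphi_{\bar p}<t$ except at $z'$. It yields
\[
m(p)\le t-z'\cdot(p-\bar p)+o(|p-\bar p|).
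\]
Since $w+m$ is locally constant, $z'=z$.

Now suppose $H:=D^2\varphi(z)\ne0$. As $H$ is traceless, $He=-\beta e$ for a unit vector $e$ and some $\beta>0$. Consider a small and thin cylinder
\[
\{z+y+se:\ y\perp e,\ |y|\le r',\ |s|\le r\}
\]
in which $\varphi_{\bar p}$ is concave in $s$, and on whose two lids $\varphi_{\bar p}<t$. By concavity, every point of the cylinder with $\varphi_{\bar p}<t$ is joined to a lid inside $\{\varphi_{\bar p}<t\}$. Hence one lid lies in $O$ and the other in a different component. So we can build competitors that cross the cylinder along any segment parallel to $e$, and elsewhere stay a fixed amount below the level $t$.

Take $p=\bar p+hk$ and the segment with $y=h\zeta$, where $k\in\R^N$ and $\zeta\perp e$. Maximizing in $s$, we obtain as $h\to0$
\[
m(p)\le t-h\,k\cdot z+h^2\Big(\frac12H\zeta\cdot\zeta-k\cdot\zeta+\frac{(k\cdot e)^2}{2\beta}\Big)+o(h^2).
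\]
Consequently
\[
\frac12D^2\chi(\bar p)k\cdot k\ge k\cdot\zeta-\frac12H\zeta\cdot\zeta-\frac{(k\cdot e)^2}{2\beta}\qquad\text{for all }k\in\R^N,\ \zeta\perp e .
\]
This forces $H>0$ on $e^\perp$ and $D^2\chi(\bar p)\ge H^{-1}$. Now \eqref{lor} gives \eqref{claim}.

\smallskip\noindent
\textbf{Step 4: admissibility.} We use the tilting argument behind Jensen's lemma. If $w$ is not admissible, there is a quadratic polynomial $\chi$ with $D^2\chi\notin\K$ such that $w-\chi$ has a strict local maximum away from $0$. For every small $a\in\R^N$, the function $w-\chi-a\cdot p$ then has a local maximum at some $p_a\ne0$.

If $\Theta(p_a)>0$, then \eqref{claim} gives $a=z-\n\chi(\n\varphi(z))$ for some $z\notin S$ with $D^2\varphi(z)=0$. By (b), such values of $a$ form a null set.

If $\Theta(p_a)=0$, then Step 2 gives $a=\n(V^*-\chi)(p_a)$. Moreover $p_a$ is not a density point of $\{\Theta=0\}$, since otherwise $D^2\chi\ge D^2V^*(p_a)>0$. So these values of $a$ lie in the image of a null set under a $C^1$ map.

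Thus a ball is covered by two null sets, a contradiction.
\end{proof}

Let $\mathcal S(V,M)$ be the class of continuous admissible functions $u\le V^*$ on $\R^N\setminus\{0\}$ with a pole of mass $M$. It does not depend on $\rho$.

\begin{proposition}\label{max}
The function $w_\rho$ is the largest element of $\mathcal S(V,M)$, and $\rho=\rho_{V,M}$.
\end{proposition}
\begin{proof}
Suppose that $u\in\mathcal S(V,M)$ exceeds $w_\rho$ at some point, which must lie in $\Sigma$. Choose $B_R\supset\Sigma$ and a small $\e>0$. The function
\[
\max\{w_\rho,\ u+\e(|p|^2-R^2)\}
\]
satisfies the assumptions of Lemma \ref{mass}, including the one for strict inequality. This contradicts \eqref{total}.

Hence $w_\rho$ depends only on $V$ and $M$, and so does the closure $\Sigma'\subset\Sigma$ of $\{w_\rho<V^*\}$. Lemma \ref{mass}, applied to $w_\rho$ and $\Sigma'$, and \eqref{total} give $|\Sigma\setminus\Sigma'|=0$. By \eqref{dens}, $\rho$ is determined by $V$ and $M$.
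\end{proof}

\begin{theorem}\label{PL}
Let $V_0,V_1\in\V$ and $t\in[0,1]$, and define $V_t\in\V$ by $V_t^*=(1-t)V_0^*+tV_1^*$. Then, for every $M>0$,
\begin{align*}
\lambda(V_t,M)&\le(1-t)\lambda(V_0,M)+t\lambda(V_1,M),\\
\E(V_t,M)&\le(1-t)\E(V_0,M)+t\,\E(V_1,M).
\end{align*}
\end{theorem}
\begin{proof}
Let $w_t$ be the function associated with $V_t$ and $\rho_{V_t,M}$. Its pole has constant $\lambda(V_t,M)$. Since $(1-t)w_0+tw_1\in\mathcal S(V_t,M)$, Proposition \ref{max} gives $(1-t)w_0+tw_1\le w_t$. Letting $p\to0$ yields the first inequality. The second follows from Lemma \ref{int}.
\end{proof}

We will use Theorem \ref{PL} in the following differentiated form.

\begin{proposition}\label{tangent}
Let $\rho$ be a $V$-stationary probability density and $\mu$ a compactly supported probability measure. There is a coupling $\pi$ of $\mu$ and $\rho$ such that
\[
I(\mu)-I(\rho)\ge-\int\n V(y)\cdot(x-y)\,d\pi(x,y).
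\]
\end{proposition}
\begin{proof}
We omit the mass $M=1$ from the notation. Fix $\psi\in\V$, apply Theorem \ref{PL} with $V_0=V$ and $V_1=\psi$, and let $\rho^t=\rho_{V_t}$. By Proposition \ref{max}, $\rho^0=\rho$.

At a point $x\in\supp\rho^t$ of largest modulus we have $V_t(x)+\Gamma(2|x|)\le\lambda(V_t)\le C$. Since $V_t\ge(\max\{V^*,\psi^*\})^*$, which is superlinear, the supports of $\rho^t$ are uniformly bounded. As $t\to0$, we have $V_t\to V$ locally uniformly. Hence $\rho^t\rightharpoonup\rho$, by lower semicontinuity of $I$ and uniqueness of the minimizer.

Next,
\[
V_t(y)\ge y\cdot\n V(y)-V_t^*(\n V(y))=V(y)+t(V^*-\psi^*)(\n V(y)).
\]
Using Theorem \ref{PL}, and then $\rho^t$ as a test measure for $\E(V)$, we get
\[
\E(\psi)-\E(V)\ge\frac{\E(V_t)-\E(V)}t\ge\int(V^*-\psi^*)(\n V)\,d\rho^t .
\]
Let $t\to0$ and put $\nu=(\n V)_\#\rho$. Since $\E(\psi)\le I(\mu)+\int\psi\,d\mu$, we find
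\begin{equation}\label{dual}
I(\mu)+\int\psi\,d\mu+\int\psi^*\,d\nu\ge I(\rho)+\int y\cdot\n V(y)\,d\rho(y).
\end{equation}

This extends to every convex Lipschitz function $\psi$. Indeed, symmetric mollification and addition of $\e|x|^2$ give $\psi_\e\in\V$ with $\psi_\e^*\le\psi^*$ and $\psi_\e\to\psi$ locally uniformly. By Kantorovich duality \cite[Chapter 2]{Vil}, we can choose such a $\psi$ and a coupling $\pi$ of $\mu$ and $\rho$ with
\[
\int\psi\,d\mu+\int\psi^*\,d\nu=\int x\cdot\n V(y)\,d\pi .
\]
Inserting this in \eqref{dual} concludes the proof.
\end{proof}

\section{Stability}

\subsection{Stability of the steady state for the energy}

We first combine Proposition \ref{tangent} with the convexity of $W$.

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\mu$ be a compactly supported probability measure, and let $\pi$ be given by Proposition \ref{tangent} with $V=W*\rho$. Set
\[
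b(v,v'):=W(v)-W(v')-\n W(v')\cdot(v-v'),
\]
which is positive unless $v=v'$. Since $\n W$ is odd,
\[
\frac12\iint\n W(y-y')\cdot\big((x-x')-(y-y')\big)\,d\pi\,d\pi'=\int\n V(y)\cdot(x-y)\,d\pi ,
\]
where $d\pi'$ stands for $d\pi(x',y')$. Therefore
\begin{equation}\label{breg}
\F(\mu)-\F(\rho)\ge\frac12\iint b(x-x',y-y')\,d\pi\,d\pi'\ge0 .
\end{equation}
If $\F(\mu)=\F(\rho)$, then $x-y$ is constant $\pi$-almost everywhere, so $\mu$ is a translate of $\rho$.
\end{proof}

From now on $W=|x|^q/q$ with $q>1$. By Lemma \ref{bounds} and Theorem \ref{rigid}, there is exactly one steady state $\rho_*$ with barycenter $0$. By uniqueness it is radial. Write $\xi_*$ and $U_*$ for $\xi_{\rho_*}$ and $U_{\rho_*}$.

By \eqref{dens}, $\Delta\xi_*$ vanishes almost everywhere on the support and equals $U_*>0$ outside it. So $r^{N-1}\xi_*'(r)$ is nondecreasing, and it is strictly increasing outside the support. It follows that, for some $R_*>0$,
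\begin{equation}\label{ball}
\rho_*=U_*\mathbf 1_{B_{R_*}},\qquad\xi_*'(r)=r^{1-N}\int_{R_*}^{\max\{r,R_*\}}U_*(s)\,s^{N-1}\,ds .
\end{equation}

\begin{proposition}\label{talagrand}
For every $R>0$ there is $c>0$ such that
\[
c\,d_2(\mu,\rho_*)^2\le\F(\mu)-\F(\rho_*)
\]
for all probability measures $\mu$ supported in $B_R$ with barycenter $0$.
\end{proposition}
\begin{proof}
Choose $r>0$ such that every ball of radius $r$ has $\rho_*$-measure at most $1/4$. For bounded $v,v'$ with $|v'|\ge r$ we have $b(v,v')\ge c|v-v'|^2$. With $Z=x-y$ and $Z'=x'-y'$, inequality \eqref{breg} gives
\[
\F(\mu)-\F(\rho_*)\ge c\iint_{|y-y'|\ge r}|Z-Z'|^2\,d\pi\,d\pi' .
\]
Now average the inequality $|Z-Z'|^2\le2|Z-Z''|^2+2|Z'-Z''|^2$ over the pairs $(x'',y'')$ with $y''\notin B_r(y)\cup B_r(y')$, which have $\pi$-measure at least $1/2$. This shows that the last integral is at least $\frac18\iint|Z-Z'|^2$. Since $\int Z\,d\pi=0$, we have $\iint|Z-Z'|^2=2\int|Z|^2\,d\pi\ge2d_2(\mu,\rho_*)^2$.
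\end{proof}

\subsection{The {\L}ojasiewicz inequality}

The next result is the second inequality in \eqref{pair}. It assumes no lower bound on $\rho$ and no regularity of its support.

\begin{theorem}\label{loj}
Let $\Lambda:=1+\max_{\overline B_{R_*+1}}U_*$. There are $\delta,C>0$, depending only on $N$ and $q$, such that
\[
\F(\rho)-\F(\rho_*)\le C\,\D(\rho)
\]
for every probability density $\rho\le\Lambda$ with barycenter $0$, $\supp\rho\subset B_{R_*+\delta}$ and $d_2(\rho,\rho_*)\le\delta$.
\end{theorem}

\begin{proof}
Write $\xi=\xi_\rho$ and $U=U_\rho$. We fix a small $\e>0$, and then choose $\eta$, $r_0$ and $\delta$, in this order. Constants denoted by $C$ do not depend on $\e$.

\smallskip\noindent
\textbf{Step 1: $\xi$ is almost minimal on the support.} For $y\in\supp\rho$ set
\[
u_y(x):=\frac{\xi(y+x)-\xi(y)}{U(y)} .
\]
Call a radius $r$ \emph{good} for $y$ if
\[
|\n\xi(y)|\le\eta r\qquad\text{and}\qquad\int_{B_r(y)}\rho|\n\xi|^2\le\eta r^{N+2}.
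\]
Recall that $U$ is uniformly continuous and bounded away from zero, and that $\Delta\xi=U-\rho$. So we can choose $\eta$ and $r_0$ such that Lemma \ref{flat} applies to $r^{-2}u_y(r\,\cdot)$ whenever $r\le r_0$ is good and $u_y$ is flat at scale $r$.

By \eqref{ball}, uniformly for $y\in\overline B_{R_*}$ and $x\in B_r$, we have as $r\to0$
\[
\n\xi_*(y+x)=U_*(y)\,(x\cdot e-s)_+\,e+o(r),\qquad e=\frac y{|y|},\quad s=R_*-|y|
\]
(with any $e$ if $y=0$). Take $r_0$ small and then $\delta$ small. By \eqref{cont}, for every $y\in\supp\rho$ the function $u_y$ is flat at scale $r_0$, and all radii in $[r_0/2,r_0]$ are good. Let $\ell(y)\le r_0/2$ be the supremum of the radii in $(0,r_0]$ that are not good, with $\ell(y)=0$ if there are none. We claim that
\begin{equation}\label{almost}
\xi(y)-\xi(x)\le C\e\big(|x-y|^2+\ell(y)^2\big)\qquad\text{for all }y\in\supp\rho,\ x\in\overline B_{R_*}.
\end{equation}

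If $|x-y|\ge\kappa r_0$, this holds for small $\delta$ by \eqref{cont}, because $\xi_*$ is constant on $\overline B_{R_*}$. So let $0<|x-y|<\kappa r_0$. Iterating Lemma \ref{flat}, we obtain scales $r_0>r_1>\dots$ at which $u_y$ is flat, with $\theta_0\le r_{j+1}/r_j\le\kappa$. The iteration continues as long as $r_j>\ell(y)$, and for such $j$ we have $u_y\ge-\e r_j^2$ in $B_{\kappa r_j}$.

Take the last $j$ with $r_j>\max\{\ell(y),|x-y|/\kappa\}$. Then $r_j\le\theta_0^{-1}\max\{\ell(y),|x-y|/\kappa\}$, and \eqref{almost} follows.

\smallskip\noindent
\textbf{Step 2: the dissipation controls $\ell$.} We have $\ell\le\max\{|\n\xi|/\eta,\ell_1\}$, where $\ell_1(y)$ is the supremum of the radii $r\le r_0$ for which the integral condition fails. If $\ell_1(y)>0$, choose such a radius $r(y)\ge\ell_1(y)/2$.

Vitali's lemma selects disjoint balls $B_{s_i}(y_i)$, with $s_i=r(y_i)$, such that each of these points $y$ lies in some $B_{5s_i}(y_i)$ with $r(y)\le2s_i$. Hence
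\[
\int\ell_1^2\,d\rho\le C\sum_is_i^{N+2}\le\frac C\eta\sum_i\int_{B_{s_i}(y_i)}\rho|\n\xi|^2\le\frac C\eta\,\D(\rho).
\]
Put $\mu=\rho-\rho_*$. Integrating \eqref{almost} against an optimal coupling of $\rho$ and $\rho_*$, we obtain
\begin{equation}\label{first}
\int\xi\,d\mu\le C\e\,d_2(\rho,\rho_*)^2+C_\e\,\D(\rho).
\end{equation}

\smallskip\noindent
\textbf{Step 3: conclusion.} Regard $\F$ as a quadratic form on signed measures. Then
\begin{equation}\label{expand}
\F(\rho)-\F(\rho_*)=\int\xi\,d\mu-\F(\mu).
\end{equation}
If $f$ is bounded, supported in $\overline B_{R_*}$, and has zero integral, then $\rho_*+hf\ge0$ for small $h$ and $\int\xi_*f=0$. So $\F(f)\ge0$ by Theorem \ref{rigid}.

We apply this to the image of $\mu$ under $x\mapsto x/s$, where $s=1+\delta/R_*$. By homogeneity,
\[
s^{N-2}I(\mu)+s^{-q}\big(\F(\mu)-I(\mu)\big)\ge0 .
\]
Together with \eqref{loeper}, this gives
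\[
\F(\mu)\ge-(s^{N-2+q}-1)\,I(\mu)\ge-C\delta\,d_2(\rho,\rho_*)^2 .
\]
From \eqref{first} and \eqref{expand} we now get
\[
\F(\rho)-\F(\rho_*)\le C(\e+\delta)\,d_2(\rho,\rho_*)^2+C_\e\,\D(\rho).
\]
For small $\e$ and $\delta$, Proposition \ref{talagrand} lets us absorb the first term on the right.
\end{proof}

\subsection{Stability of the flow}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
The statements on $\rho_*$ were proved above. After a translation we may assume $\tau=0$. Let $R(t)$ be as in Lemma \ref{bounds}.

\smallskip\noindent
\textbf{Step 1: the solution approaches $\rho_*$.} By Lemma \ref{bounds} and uniqueness, $\rho_{t_n}\to\rho_*$ along some sequence $t_n\to\infty$. The energy is monotone, and continuous by \eqref{cont}, so $\F(\rho_t)\to\F(\rho_*)$. Proposition \ref{talagrand} gives $d_2(\rho_t,\rho_*)\to0$.

By \eqref{cont}, $\n\xi_{\rho_t}\to\n\xi_*$ and $U_{\rho_t}\to U_*$ uniformly on a ball containing all the supports. In particular, for almost every $t$,
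\begin{equation}\label{radius}
R'(t)\le-\xi_*'(R(t))+C\,d_2(\rho_t,\rho_*)^\alpha .
\end{equation}
Since $\xi_*'>0$ on $(R_*,\infty)$, we get $\limsup R(t)\le R_*$. By \eqref{logistic}, $\|\rho_t\|_\infty\le\Lambda$ for large $t$. Hence there is $T$ such that $\rho_t$ satisfies the assumptions of Theorem \ref{loj} for all $t\ge T$.

\smallskip\noindent
\textbf{Step 2: exponential decay of the energy.} For $t\ge T$, identity \eqref{energy} and Theorem \ref{loj} give
\[
\frac d{dt}\big(\F(\rho_t)-\F(\rho_*)\big)\le-c\,\big(\F(\rho_t)-\F(\rho_*)\big),\qquad c=c(N,q)>0 .
\]
Gronwall's lemma and Proposition \ref{talagrand} yield (i).

\smallskip\noindent
\textbf{Step 3: the support and the density.} Below, $c$ may decrease but depends only on $N$ and $q$. By \eqref{ball}, $\xi_*'(r)\ge c(r-R_*)$ on $[R_*,R_*+1]$. So (i) and \eqref{radius} give $R(t)\le R_*+Ce^{-ct}$.

By \eqref{cont} it follows that $|\n\xi_{\rho_t}|\le Ce^{-ct}$ on $\supp\rho_t$. Thus every trajectory in the support converges to a point $X_\infty\in\overline B_{R_*}$, and
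\[
|X_t-X_\infty|+|U_{\rho_t}(X_t)-U_*(X_\infty)|\le Ce^{-ct}
\]
uniformly. By \eqref{logistic}, the function $k=1/U_*(X_\infty)-1/\rho_t(X_t)$ satisfies
\[
k'=-U_{\rho_t}(X_t)\,k+O(e^{-ct}),
\]
and $k(T)$ is uniformly bounded above. Hence $k\le Ce^{-ct}$, and therefore
\[
\rho_t\le(U_*+Ce^{-ct})\,\mathbf 1_{B_{R_*+Ce^{-ct}}}\quad\text{a.e.}
\]
The masses of $\rho_t$ and $\rho_*$ agree, so \eqref{ball} gives $\|\rho_t-\rho_*\|_{L^1}=2\int(\rho_t-\rho_*)_+\le Ce^{-ct}$. This proves (ii).
\end{proof}

\appendix
\section{Proof of Lemma \ref{flat}}\label{app}

We use Caffarelli's theorem \cite{Caf} in the following form. Let $u\ge0$ solve $\Delta u=\mathbf 1_{\{u>0\}}$ near $0\in\partial\{u>0\}$, and let $\{u=0\}$ have positive density at $0$. Then, along a sequence $r\to0$, the functions $r^{-2}u(r\,\cdot)$ converge in $C^1_{loc}$ to $\frac12(x\cdot e)_+^2$ for some unit vector $e$. The directional monotonicity argument in Step 2 is standard; see \cite{CSS,PSU}.

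\begin{proof}
\textbf{Step 1: the limit problem.} Let $u_n$ satisfy the assumptions with $\eta_n\to0$. Along a subsequence, $u_n\to u$ in $C^1_{loc}(B_1)$ and $f_n\to f$ weakly-$*$ in $L^\infty$. The limit $u\in W^{2,s}_{loc}$, $s<\infty$, is flat at scale $1$, with some direction $e$. It satisfies $u(0)=|\n u(0)|=0$, $\Delta u=1-f$ and $f|\n u|^2=0$. Since $D^2u=0$ almost everywhere on $\{\n u=0\}$,
\[
\Delta u=\mathbf 1_{\{\n u\ne0\}} .
\]
We will show that, if $\e_0=\e_0(N)$ is small, then $u\ge0$ in $B_\kappa$, and $u$ is flat with constant $\e_0/2$ at some scale $\theta\in(0,\kappa]$. The lemma then follows by arguing twice by contradiction: first to find $\theta_0$, and then to find $\eta$ for a given $\e$.

\smallskip\noindent
\textbf{Step 2: monotonicity in a wide cone.} Let $a=1/(2\sqrt N)$ and $\mathcal C=\{x:x\cdot e>a|x|\}$. For a unit vector $e'\in\mathcal C$, set
\[
v=a^{-1}\partial_{e'}u-|\n u|^2 .
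\]
By flatness, $v\ge-C(N)\e_0$ in $B_1$. In the open set $\{\n u\neq0\}$ we have $\Delta v=-2|D^2u|^2\le-2/N$.

Suppose $v(x_0)<0$ for some $x_0\in B_{1/2}$. Then $v+N^{-2}|x-x_0|^2$ is superharmonic in $\{\n u\ne0\}\cap B_{1/4}(x_0)$ and negative at $x_0$. For small $\e_0$ it is nonnegative on the boundary of this set, a contradiction. Hence $u$ is nondecreasing in $B_{1/2}$ in every direction of $\mathcal C$.

\smallskip\noindent
\textbf{Step 3: reduction to the obstacle problem.} Let $z\in B_\kappa$ be a critical point of $u$. The function $u(z)-u$ is nonnegative and superharmonic in $(z-\mathcal C)\cap B_{1/4}(z)$. Suppose it does not vanish identically. Then it is positive, and near $z$ it dominates a multiple of the positive homogeneous harmonic function that vanishes on the boundary of a slightly narrower cone.

For the cone $\{x\cdot e>|x|/\sqrt N\}$ this function is $N(x\cdot e)^2-|x|^2$, of degree $2$. Our cone is wider, so the degree is less than $2$. This contradicts $\n u(z)=0$, since $u\in C^{1,\beta}$ for every $\beta<1$. Hence $u=u(z)$ on $(z-\mathcal C)\cap B_{1/4}(z)$.

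This set contains $-e/8$, and the origin is itself critical. So $u(-e/8)=0$, and $u$ vanishes at every critical point in $B_\kappa$. By Step 2, $u\ge u(-e/8)=0$ in $B_\kappa$. Therefore $\Delta u=\mathbf 1_{\{u>0\}}$ in $B_\kappa$, and $\{u=0\}$ contains a cone with vertex $0$. Either $u$ vanishes near $0$, or Caffarelli's theorem applies. In both cases $u$ is flat with constant $\e_0/2$ at some scale $\theta\le\kappa$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).
\bibitem{BCY} D. Balagu\'e, J. A. Carrillo, Y. Yao, \emph{Confinement for repulsive-attractive kernels}, Discrete Contin. Dyn. Syst. Ser. B 19 (2014).
\bibitem{BLL} A. L. Bertozzi, T. Laurent, F. L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012).
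\bibitem{BM} E. Bierstone, P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{BL} S. G. Bobkov, M. Ledoux, \emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. 10 (2000).
\bibitem{Bor} C. Borell, \emph{Capacitary inequalities of the Brunn--Minkowski type}, Math. Ann. 263 (1983).
\bibitem{BCH} A. Burchard, R. Choksi, E. Hess-Childs, \emph{On the strong attraction limit for a class of nonlocal interaction energies}, Nonlinear Anal. 198 (2020).
\bibitem{Caf} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).
\bibitem{CSS} L. A. Caffarelli, J. Salazar, H. Shahgholian, \emph{Free-boundary regularity for a problem arising in superconductivity}, Arch. Ration. Mech. Anal. 171 (2004).
\bibitem{CCP} J. A. Ca\~nizo, J. A. Carrillo, F. S. Patacchini, \emph{Existence of compactly supported global minimisers for the interaction energy}, Arch. Ration. Mech. Anal. 217 (2015).
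\bibitem{CDM} J. A. Carrillo, M. G. Delgadino, A. Mellet, \emph{Regularity of local minimizers of the interaction energy via obstacle problems}, Comm. Math. Phys. 343 (2016).
\bibitem{CS} J. A. Carrillo, R. Shu, \emph{From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{CHM} D. Chafa\"i, A. Hardy, M. Ma\"ida, \emph{Concentration for Coulomb gases and Coulomb transport inequalities}, J. Funct. Anal. 275 (2018).
\bibitem{DDKK} D. De Gennaro, A. Diana, A. Kubin, A. Kubin, \emph{Stability of the surface diffusion flow and volume-preserving mean curvature flow in the flat torus}, arXiv preprint (2023).
\bibitem{DK} D. De Gennaro, A. Kubin, \emph{Dynamical stability for the periodic modified Mullins--Sekerka flow}, arXiv:2609.37201.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
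\bibitem{FH} R. C. Fetecau, Y. Huang, \emph{Equilibria of biological aggregations with nonlocal repulsive-attractive interactions}, Phys. D 260 (2013).
\bibitem{FHK} R. C. Fetecau, Y. Huang, T. Kolokolnikov, \emph{Swarm dynamics and equilibria for a nonlocal aggregation model}, Nonlinearity 24 (2011).
\bibitem{GW} S. Gleason, T. Wolff, \emph{Lewy's harmonic gradient maps in higher dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{JMOS} V. Julin, M. Morini, F. Oronzio, E. Spadaro, \emph{A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D}, arXiv:2406.17691.
\bibitem{Led} M. Ledoux, \emph{A (one-dimensional) free Brunn--Minkowski inequality}, C. R. Math. Acad. Sci. Paris 340 (2005).
\bibitem{Loe} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).
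\bibitem{Lop} O. Lopes, \emph{Uniqueness and radial symmetry of minimizers for a nonlocal variational problem}, Commun. Pure Appl. Anal. 18 (2019).
\bibitem{OV} F. Otto, C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000).
\bibitem{PSU} A. Petrosyan, H. Shahgholian, N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Amer. Math. Soc., 2012.
\bibitem{Ser} S. Serfaty, \emph{Coulomb gases and Ginzburg--Landau vortices}, Eur. Math. Soc., 2015.
\bibitem{Shu} R. Shu, \emph{Extended convexity and uniqueness of minimizers for interaction energies}, preprint (2025).
\bibitem{ST} R. Shu, E. Tadmor, \emph{Newtonian repulsion and radial confinement: convergence toward steady state}, Math. Models Methods Appl. Sci. 31 (2021).
\bibitem{TW} N. S. Trudinger, X.-J. Wang, \emph{Hessian measures II}, Ann. of Math. 150 (1999).
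\bibitem{Vil} C. Villani, \emph{Topics in optimal transportation}, Amer. Math. Soc., 2003.
\end{thebibliography}
\end{document}
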